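\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
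\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title{On automatic continuity for stable metric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove a continuous counterpart of the small index theorem of
  Hodges, Hodkinson, Lascar and Shelah.
  The automorphism group of a homogeneous, $\aleph_0$-categorical,
  stable metric structure has the small index property if and only if
  every compact quotient of an open subgroup has it.
  Under a chain condition, which always holds for discrete structures,
  the same criterion characterises automatic continuity.
  The known theorems for the unitary group and for the group of measure
  preserving transformations are special cases.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with recovering the topology of the automorphism
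group of a stable metric structure from the abstract group.
A Polish group has the \emph{small index property} if its subgroups of
index less than $2^{\aleph_0}$ are open.
It has \emph{automatic continuity} if all its homomorphisms into
separable topological groups (equivalently, into Polish groups) are
continuous.

Our motivation is a problem raised at the end of \cite{Ben08}.
Hodges, Hodkinson, Lascar and Shelah \cite{HHLS93} proved the small index
property for countable $\aleph_0$-categorical $\aleph_0$-stable structures
by means of generic tuples of automorphisms, and Kechris and Rosendal
\cite{KR07} showed that such ample generics yield automatic continuity.
Ben Yaacov asked whether this theory extends to separably categorical
metric structures.
He proposed to look for tuples which are generic up to small
perturbations, and singled out the $\aleph_0$-stable case.

Such tuples were found by Ben Yaacov, Berenstein and Melleray \cite{BBM13}
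for the probability algebra, the Hilbert space and the Urysohn sphere.
Automatic continuity for the three groups was proved in \cite{BBM13},
by Tsankov \cite{Tsa13} and by Sabok \cite{Sab19}, respectively.
Sabok also gave a sufficient condition covering all three
(see Malicki \cite{Mal16} for a related one).
It applies to homogeneous structures, and requires, besides independent
amalgamation, that partial automorphisms extend to automorphisms of
finitely generated substructures and that there be enough
``weakly isolated sequences''.
These conditions have to be verified for each structure separately.
As far as we know, there has been no metric theorem deriving the
conclusion from stability, as \cite{HHLS93} does in the discrete case.

We prove such a theorem.
Let $M$ be separable, homogeneous, $\aleph_0$-categorical and stable
(not necessarily $\aleph_0$-stable), and let $G=\Aut(M)$.
Both properties above pass to open subgroups and to quotients, so a
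compact quotient of an open subgroup of $G$ can be an obstruction.
Theorem~\ref{thm:SIP} says that for the small index property it is the
only one: every subgroup of index less than $2^{\aleph_0}$ contains the
kernel of such a quotient.
Theorem~\ref{thm:AC} says that it is also the only obstruction to
automatic continuity, provided that the algebraically closed subsets of the
algebraic closure of a finite tuple satisfy the descending chain condition.
In particular, if $G$ is connected and
$\acl(\emptyset)=\dcl(\emptyset)$, then $G$ has no proper subgroup of
small index, and given the chain condition it has automatic continuity.

We do not construct generic tuples, and make no use of them.
Homogeneity, which is also assumed in \cite{Sab19,Mal16}, is automatic
for discrete $\aleph_0$-categorical structures.
For metric ones it is a real restriction, which excludes the $L^p$ Banach
lattices.

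The main difficulty has no discrete analogue.
In a discrete structure, controlling a homomorphism on the stabiliser of
a finite tuple means controlling it near the identity.
In a metric structure the stabiliser is usually nowhere dense.
One can try to generate a large subgroup by two nearby stabilisers, but
the length of the words needed is not bounded, and each letter contributes
an error.
We show that the total error depends only on the number of stabilisers
used, and not on the length of the words.
For Hilbert spaces and discrete targets, the passage from two finite
supports to their intersection appears in work of Lieberman, Rosický and
Vasey \cite{LRV19} on finitary functors, continued by Chen and Trindade
\cite{CT25}.
The idea of treating small index subgroups modulo algebraic closures goes
back to Lascar \cite{Las91}.

\medskip

Section~\ref{sec:Small} collects properties of algebraic closures of
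finite tuples, and identifies the compact quotients which will occur.

Section~\ref{sec:Factor} factors certain sequences in $G$ through four
copies of $\Aut(\bQ,<)$.

Section~\ref{sec:Gauge} uses this to show that a homomorphism is small on
some stabiliser, and then that it is small on all stabilisers close to the
identity.

Section~\ref{sec:Main} passes to intersections and proves the main
theorems.

Section~\ref{sec:Qst} discusses what is left open.

\medskip

We use continuous logic and its stability theory as presented in
\cite{BU10,BBHU08}, and imaginaries as in \cite[Section~1]{Ben18}.
Sets consist of imaginaries of a large saturated model, and $\acl$ and
$\dcl$ are computed among imaginaries.
A set is \emph{in $M$} if it is contained in $M^\eq$.
A \emph{real tuple} is a finite tuple in the home sort.
We write $\ind$ for non forking independence, $AB$ for $A\cup B$, and
$G_A$ for the pointwise stabiliser of $A$.

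\section{Small sets}
\label{sec:Small}

\begin{conv}
  \label{conv:M}
  Until the end of Section~\ref{sec:Main}, $M$ is a separable metric
  structure in a countable language whose theory is stable and
  $\aleph_0$-categorical, and $G=\Aut(M)$ carries the topology of
  pointwise convergence.
  We assume that $M$ is \emph{homogeneous}: real tuples of the same type
  are conjugate under $G$.
\end{conv}

\subsection{Consequences of homogeneity}

\begin{dfn}
  A set is \emph{small} if it is contained in $\acl(a)$ for some real
  tuple $a$.
  It is \emph{closed} if it is small and algebraically closed.
  A \emph{code} for a set is an imaginary interdefinable with it.
\end{dfn}

Finite unions of small sets are small.
We need the following from \cite[Section~1]{Ben18}.

\begin{fct}
  \label{fct:BY}
  Let $N$ be separable and $\aleph_0$-categorical.
  Every subset of $N^\eq$ has a code.
  The expansion $(N,a)$ is $\aleph_0$-categorical if and only if
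  $\Aut(N)$ is transitive on the realisations of $\tp(a)$ in $N$.
  If so, $(N,B)$ is $\aleph_0$-categorical for every
  $B\subseteq\acl(a)$.
\end{fct}

\begin{lem}
  \label{lem:Small}
  Let $A$ be a small set with code $\alpha$.
  \begin{enumerate}
  \item If $N$ is a separable model containing $A$, then every elementary
    map $A\to M^\eq$ extends to an isomorphism $N\to M$.
  \item If $A$ is in $M$, then $(M,\alpha)$ is $\aleph_0$-categorical,
    $A$ is precompact in each sort, and every element of $M^\eq$ with
    precompact $G_A$-orbit belongs to $\acl(A)$.
  \item If $A$ is in $M$, then $G\alpha$ is complete and the orbit map
    $G\to G\alpha$ is open.
  \end{enumerate}
\end{lem}
\begin{proof}
  Say $A\subseteq\acl(a)$.
  A separable model containing $a$ is isomorphic to $M$, hence
  homogeneous.
  By Fact~\ref{fct:BY} the theory remains $\aleph_0$-categorical when
  $\alpha$ is named.
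  This gives (i) and the first assertion of (ii).

  By the Ryll-Nardzewski Theorem, the closures of $G_A$-orbits in a sort
  are the sets of realisations of types over $A$, and they form a compact
  metric space.
  The points of $A$ in that sort are among them, so they form a precompact
  set.
  If the realisations of a type over $A$ in $M$ form a compact set $X$,
  then by (i) its realisations in any separable $N\succeq M$ form a set
  isometric to $X$ and containing $X$, hence equal to $X$.
  The type is therefore algebraic.

  Finally, by (i), $G\alpha$ is the set of all realisations of
  $\tp(\alpha)$ in $M$.
  It is thus complete, and Effros' Theorem applies.
\end{proof}

Besides the usual forking calculus, we shall constantly use two principles.
The first is \emph{extension}: if $A\subseteq B$ are small, $E$ is a small
set in $M$ and $f\colon A\to M^\eq$ is elementary, then $f$ extends to an
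elementary $f\colon B\to M^\eq$ with $fB\ind_{fA}E$.
(Find such an extension with values in the saturated model, and move its
image into $M$ over $fA\cup E$ by Lemma~\ref{lem:Small}.)
The second is \emph{gluing}, a restatement of stationarity: let
$C\subseteq A\cap B$ be closed, and let $f$ and $f'$ be elementary maps on
$A$ and $B$ which agree on $C$.
If $A\ind_CB$ and $fA\ind_{fC}f'B$, then $f\cup f'$ is elementary.

\begin{lem}
  \label{lem:Dense}
  Let $(A_i)$ be a non empty family of closed sets in $M$, with
  intersection $C$.
  Then the subgroups $G_{A_i}$ generate a dense subgroup of $G_C$.
\end{lem}
\begin{proof}
  Let $L$ be the group they generate and let $b$ be a real tuple in $M$.
  The function $P(x)=d(x,Lb)$ is continuous and $G_{A_i}$-invariant, so it
  is a predicate definable over $A_i$, by the Ryll-Nardzewski Theorem.
  Its canonical parameter thus belongs to every $A_i$, and so to $C$.
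  For $g\in G_C$ we get $P(gb)=P(b)=0$.
\end{proof}

\subsection{Locally invariant sets}

\begin{dfn}
  A closed set $C$ in $M$ is \emph{locally invariant} if its setwise
  stabiliser $U_C=\{g\in G\colon gC=C\}$ is open.
\end{dfn}

\begin{lem}
  \label{lem:LocInv}
  Let $C$ and $B$ be closed sets in $M$.
  \begin{enumerate}
  \item If $gC\subseteq B$ for all $g$ in a neighbourhood of $1$, then $C$
    is locally invariant.
  \item If $C$ is locally invariant, then the quotient group $U_C/G_C$ is
    compact.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $\gamma\in C$ be a code for $C$.
  We use Lemma~\ref{lem:Small} throughout.

  (i) Some ball $Y$ around $\gamma$ in $G\gamma$ is contained in $B$, and
  is therefore precompact.
  It is also $G_C$-invariant, so $Y\subseteq\acl(C)=C$.
  Thus $gC\subseteq C$ and $g^{-1}C\subseteq C$ for all $g$ close to $1$.

  (ii) The $U_C$-orbits in $G\gamma$ are open, and so they are also
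  complete.
  The orbit $U_C\gamma$ is contained in $C$, so it is compact, and it is
  homeomorphic to $U_C/G_C$.
\end{proof}

\begin{dfn}
  We say that $M$ satisfies the \emph{chain condition} if there is no
  infinite strictly decreasing sequence of closed sets.
\end{dfn}

This condition serves only to put two nearby sets in general position.

\begin{lem}
  \label{lem:GenPos}
  Assume the chain condition.
  Let $A$ be a closed set in $M$ and $W$ an open neighbourhood of $1$.
  Then $A\cap wA$ is locally invariant for some $w\in W$.
\end{lem}
\begin{proof}
  Choose $w\in W$ so that $C=A\cap wA$ is minimal.
  Let $\alpha$ code $A$, and let $B=wA$, $\beta=w\alpha$.
  If $C$ is not locally invariant, Lemma~\ref{lem:LocInv} provides $v$
  arbitrarily close to $1$ with $C\nsubseteq vB$.
  Choose $s\in G_B$ such that $svB\ind_BA$.
  Since $d(sv\beta,\beta)=d(v\beta,\beta)$ and $W\alpha$ is open in
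  $G\alpha$, we may assume that $svB=w'A$ for some $w'\in W$.
  By independence $A\cap w'A\subseteq A\cap B=C$.
  As $s$ fixes $C$ we have $C\nsubseteq w'A$, which contradicts minimality.
\end{proof}

\section{Factorisation of sequences}
\label{sec:Factor}

Let $\Sigma=\Aut(\bQ,<)$.
In this section we build four actions of $\Sigma$ on $M$ together with
factorisations of a sequence of automorphisms.
The actions are of Ehrenfeucht--Mostowski type.
The method of solving an equation by a back-and-forth which preserves
independence conditions is inspired by Tent and Ziegler \cite{TZ13}.

\subsection{Systems and charts}

The letters $F,J,K$ denote finite subsets of $\bQ$.

\begin{dfn}
  A \emph{system} is an increasing family $Z=(Z_F)$ of closed sets
  satisfying $Z_F\ind_{Z_{F\cap K}}Z_K$, together with an action of
  $\Sigma$ on $\bigcup_F Z_F$ by elementary maps.
  We require that $\sigma Z_F=Z_{\sigma F}$, and that $\sigma$ be the
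  identity on $Z_F$ whenever it is the identity on $F$.
\end{dfn}

The constant family $\acl(\emptyset)$ with the trivial action is a system.

\begin{lem}
  \label{lem:System}
  Let $Z$ be a system, $F\subsetneq F'$, and let $B\supseteq Z_F$ be
  closed.
  There is a system $Z'$, extending the sets and the action of $Z$, such
  that $Z'_K=Z_K$ for $|K|<|F'|$ and $Z'_{F'}$ contains a conjugate of $B$
  over $Z_F$.
\end{lem}
\begin{proof}
  Let $\beta$ code $B$, and extend $\tp(\beta/Z_F)$ to a type $p$ over
  $Z_{F'}$.
  For $|J|=|F'|$ let $p_J=\sigma p$, where $\sigma F'=J$; this does not
  depend on the choice of $\sigma$.
  Choose $\beta_J\models p_J$ so that each $\beta_J$ is independent over
  $Z_J$ from the union of $\bigcup_KZ_K$ and all the other $\beta_{J'}$.
  By stationarity, setting $\sigma\beta_J=\beta_{\sigma J}$ extends the
  action to an action by elementary maps.
  Let
  \[
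    Y_K=Z_K\cup\{\beta_J\colon J\subseteq K\},\qquad Z'_K=\acl(Y_K).
  \]
  These sets are small.
  Starting from $Z_K\ind_{Z_{K\cap K'}}Z_{K'}$ and adjoining the relevant
  $\beta_J$ one at a time, those with $J\subseteq K\cap K'$ first, we
  obtain $Y_K\ind_{Y_{K\cap K'}}Y_{K'}$, and so the same for $Z'$.

  It remains to extend the action to the algebraic closures.
  Enumerate the sets $Y_K$ compatibly with the action, and choose codes
  $\gamma_K$ for $Z'_K$ so that $\tp(Y_K,\gamma_K)$ depends only on $|K|$.
  By Ramsey's Theorem, any finitely many formulae in
  $\bigl(Y_K,(\gamma_J)_{J\subseteq K}\bigr)$ are constant, up to a
  prescribed error, as $K$ ranges over the subsets of the appropriate size
  of some infinite set of rationals.
  Any finite set can be moved into that infinite set by $\Sigma$, which acts
  elementarily on $\bigcup_KY_K$.
  By compactness we may therefore choose the $\gamma_K$ anew, with the
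  same types over $Y_K$, so that
  $\tp\bigl(Y_K,(\gamma_J)_{J\subseteq K}\bigr)$ depends only on $|K|$.
  Now $\sigma\gamma_K=\gamma_{\sigma K}$ extends the action elementarily,
  and it extends uniquely to the sets $\dcl(\gamma_K)=Z'_K$.
\end{proof}

\begin{dfn}
  A \emph{chart} is a triple $(Z,F,u)$, where $Z$ is a system and
  $u\colon Z_F\to M^\eq$ is elementary.
  Its \emph{image} is the closed set $uZ_F$.
  A chart $(Z',F',u')$ \emph{extends} it if $Z'$ extends $Z$,
  $Z'_K=Z_K$ for $|K|\leq|F|$, $F'\supseteq F$ and $u'\supseteq u$.
\end{dfn}

An increasing bijection $\sigma\colon J\to K$ between subsets of $F$ induces
an elementary bijection
$\hat\sigma=u\sigma u^{-1}\colon uZ_J\to uZ_K$.
This map does not change when the chart is extended.

\begin{lem}
  \label{lem:Chart}
  Let $(Z,F,u)$ be a chart with image $S$.
  \begin{enumerate}
  \item Let $B\supseteq S$ be closed and $E$ small, both in $M$, and let
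    $q\in\bQ$.
    There is an extension $(Z',F',u')$ with $q\in F'$, whose image
    contains $B$ and is independent from $E$ over $B$.
  \item Let $\sigma$ be an increasing bijection between subsets of $F$.
    Let $y\colon S\to M^\eq$ be an elementary extension of $\hat\sigma$
    with $yS\ind_{\ran\hat\sigma}S$.
    Then in some extension of the chart, $y$ is induced by an extension of
    $\sigma$ with domain $F$.
  \end{enumerate}
\end{lem}
\begin{proof}
  (i) Take $F'\supsetneq F$ containing $q$.
  By Lemma~\ref{lem:System} there is a system $Z'$ such that $u$ extends
  to an elementary map from a subset of $Z'_{F'}$ onto $B$.
  Apply extension.

  (ii) Let $K=\ran\sigma$, and extend $\sigma$ to an increasing map $\tau$
  on $F$ with $\tau F\cap F=K$.
  Then $Z_{\tau F}\ind_{Z_K}Z_F$, so the maps $u$ and $yu\tau^{-1}$ can be
  glued over $Z_K$.
  Extend their union to $Z_{F\cup\tau F}$.
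\end{proof}

\subsection{The back-and-forth}

Consider four charts $(Z^i,F_i,u_i)$ with images $S_i$, $1\leq i\leq4$.
An \emph{attempt} at $g\in G$ consists of an increasing bijection
$\sigma_i$ between subsets of $F_i$, for each $i$.
Given an attempt we write
\[
  y_i=\hat\sigma_i,\quad T_i=S_i\quad(i=1,2,3),\qquad
  y_4=g^{-1}\hat\sigma_4,\quad T_4=g^{-1}S_4,
\]
and read indices modulo $4$.
Thus $\dom y_i\subseteq S_i$ and $\ran y_i\subseteq T_i$.
The attempt is \emph{good} if there are closed sets
$L_i\subseteq\ran y_i\cap\dom y_{i+1}$, called its \emph{core}, such that
\[
  y_{i+1}L_i=L_{i+1},\qquad
  y_4y_3y_2y_1\text{ is the identity on }L_0,\qquad
  \ran y_i\ind_{L_i}\dom y_{i+1}.
\]
A good attempt stays good when the charts are extended.

\begin{lem}
  \label{lem:Attempt}
  Let a good attempt, an index $j$ and a small set $X$ in $M$ be given.
  The charts and the maps $\sigma_i$ can be extended to obtain a good
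  attempt in which $L_j\supseteq X$, while $\dom\sigma_{j+1}$ and
  $\ran\sigma_j$ contain the original $F_{j+1}$ and $F_j$, respectively.
\end{lem}
\begin{proof}
  Call an elementary extension $y_i'$ of $y_i$ \emph{free} if
  \[
    \dom y_i'=S_i\text{ and }\ran y_i'\ind_{\ran y_i}T_i,
    \quad\text{or}\quad
    \ran y_i'=T_i\text{ and }\dom y_i'\ind_{\dom y_i}S_i.
  \]
  Lemma~\ref{lem:Chart}(ii), applied to $\sigma_i$ or to its inverse,
  allows us to replace $y_i$ by any free extension.
  Lemma~\ref{lem:Chart}(i) allows us to enlarge either $S_i$ or $T_i$.
  These two operations are available for every $i$ and we use no others,
  so we may assume that $j=0$.
  Let $D_i=\dom y_i$ and $E_i=\ran y_i$.
  The symbols $S_i$, $T_i$ always refer to the current charts, each of
  which will be enlarged once before the final step.

  Choose a closed $B_0\supseteq XS_1T_4$ in $M$.
  Enlarge the first chart and then the fourth so that
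  \begin{equation}
    \label{eq:V0}
    B_0\subseteq S_1\cap T_4,\qquad T_4\ind_{B_0}S_1.
  \end{equation}

  Extend $y_1$ to a map $y_1'$ on $B_0$ whose image $B_1$ satisfies
  $B_1\ind_{E_1}T_1S_2$.
  As $E_1\ind_{L_1}D_2$, we have $B_1\ind_{L_1}D_2$.
  Enlarge the second chart so that $S_2\supseteq B_1$.
  Only then extend $y_1'$ to $S_1$, with image independent from $T_1S_2$
  over $B_1$.
  By transitivity $y_1'$ is free, and
  \begin{equation}
    \label{eq:V1}
    B_1\ind_{L_1}D_2,\qquad \ran y_1'\ind_{B_1}S_2.
  \end{equation}
  The same argument applied to $y_4^{-1}$ and the third chart gives a free
  extension $y_4'$ with range $T_4$, such that
  $B_3=(y_4')^{-1}B_0\subseteq T_3$ and
  \begin{equation}
    \label{eq:V3}
    B_3\ind_{L_3}E_3,\qquad T_3\ind_{B_3}\dom y_4'.
  \end{equation}

  On $L_0$ we have $y_2y_1=y_3^{-1}y_4^{-1}$.
  Extend this map to an elementary bijection $h\colon B_0\to B_2$ with
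  $B_2\ind_{L_2}T_2S_3$.
  By \eqref{eq:V1} we can glue $y_2$ and
  $h(y_1')^{-1}\colon B_1\to B_2$ over $L_1$.
  Extend their union to a map $y_2'$ on $S_2$ such that
  \[
    \ran y_2'\ind_{B_2E_2}T_2S_3.
  \]
  By \eqref{eq:V3} we can glue $y_3^{-1}$ and $hy_4'\colon B_3\to B_2$ over
  $L_3$.
  Extend their union to a map $(y_3')^{-1}$ on $T_3$ such that
  \[
    \dom y_3'\ind_{B_2D_3}S_3\cup\ran y_2'.
  \]
  Since $B_2\ind_{E_2}T_2$ and $B_2\ind_{D_3}S_3$, both $y_2'$ and $y_3'$
  are free.
  From $E_2\ind_{L_2}D_3$ and $B_2\ind_{L_2}E_2D_3$ we get
  $E_2\ind_{B_2}D_3$.
  Transitivity now gives $\ran y_2'\ind_{B_2}D_3$, and then
  \begin{equation}
    \label{eq:V2}
    \ran y_2'\ind_{B_2}\dom y_3'.
  \end{equation}

  Finally, replace each $y_i$ by $y_i'$.
  The composition $y_4'y_3'y_2'y_1'$ is the identity on $B_0$, so by
  \eqref{eq:V0}--\eqref{eq:V2} the new attempt is good, with core $(B_i)$.
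  The assertion about $\sigma_1$ and $\sigma_4$ is part of
  Lemma~\ref{lem:Chart}(ii).
\end{proof}

\begin{prp}
  \label{prp:Factor}
  Let $P\subseteq G$ meet $G_A$ for every closed set $A$ in $M$.
  Then there are homomorphisms $\theta_i\colon\Sigma\to G$ and sequences
  $\sigma_{i,n}\to1$ in $\Sigma$, $1\leq i\leq4$, such that
  \[
    \theta_4(\sigma_{4,n})\,\theta_3(\sigma_{3,n})\,
    \theta_2(\sigma_{2,n})\,\theta_1(\sigma_{1,n})\in P
    \qquad\text{for all }n.
  \]
\end{prp}
\begin{proof}
  Start with four charts of the constant system.
  At any moment a new good attempt can be opened as follows.
  Choose a closed set $B$ containing the four images, and enlarge the
  charts so that their images contain $B$ and are independent over it.
  Choose $g\in P\cap G_{S_4}$ and let $\sigma_i$ be the identity of $F_i$.
  Then $y_i$ is the identity of $S_i$, and we have a good attempt at $g$
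  with $L_i=B$.

  In countably many steps, open attempts at elements
  $g_0,g_1,\ldots$ of $P$ in this way, and in between apply
  Lemmas~\ref{lem:Chart}(i) and~\ref{lem:Attempt}.
  Fix a countable dense $M_0\subseteq M$.
  By bookkeeping we ensure that each $F_i$ increases to $\bQ$, that each
  point of $M_0$ enters every image and the set $L_0$ of every attempt, and
  that each rational enters the domain and the range of every map
  $\sigma_i$ of every attempt.

  The maps of the $n$th attempt then increase to elements
  $\sigma_{i,n}\in\Sigma$.
  These fix the sets $F_i$ as they were when the attempt was opened, so
  $\sigma_{i,n}\to1$.
  Each $Z^i_K$ is eventually constant.
  In the limit we thus have four systems and elementary maps $u_i$ defined
  on their unions, with images containing $M_0$.
  For $\sigma\in\Sigma$, the map $u_i\sigma u_i^{-1}$ restricts to an
  elementary permutation of a dense subset of $M$, and so extends to some
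  $\theta_i(\sigma)\in G$.
  Each $\theta_i$ is a homomorphism, and the displayed product agrees with
  $g_n$ on $M_0$.
\end{proof}

\section{Continuity on stabilisers}
\label{sec:Gauge}

The following notion lets us treat our two problems together.

\begin{dfn}
  A \emph{gauge} is a function $\ell\colon G\to[0,1]$ of one of two kinds:
  \begin{enumerate}
  \item $\ell(g)=d_H(\varphi(g),1)$, where $\varphi$ is a homomorphism into
    a Polish group $H$, and $d_H\leq1$ is a compatible left-invariant
    metric on $H$;
  \item the characteristic function of $G\setminus H$, where $H$ is a
    subgroup of index less than $2^{\aleph_0}$.
  \end{enumerate}
  For $X\subseteq G$ we write $\ell(X)=\sup_{g\in X}\ell(g)$.
\end{dfn}

From now on $\ell$ is a gauge.
It satisfies $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and
$\ell(gh)\leq\ell(g)+\ell(h)$.
For $\eps>0$, any continuum many elements of $G$ include two, $g$ and $h$,
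with $\ell(g^{-1}h)\leq\eps$.

\begin{fct}
  \label{fct:Q}
  The group $\Aut(\bQ,<)$ has the small index property
  (Truss \cite{Tru89}) and automatic continuity
  (Rosendal and Solecki \cite{RS07}).
\end{fct}

\begin{lem}
  \label{lem:OneStab}
  For every $\eps>0$ there is a closed set $A$ in $M$ with
  $\ell(G_A)\leq\eps$.
\end{lem}
\begin{proof}
  Otherwise apply Proposition~\ref{prp:Factor} to
  $P=\{g\colon\ell(g)>\eps\}$.
  By Fact~\ref{fct:Q} we have $\ell(\theta_i(\sigma_{i,n}))\to0$ for each
  $i$, so the products eventually leave $P$.
\end{proof}

This says nothing yet about a set which is merely close to containing $A$.
We deal with such sets by a Cantor tree argument.
The tree is built so that the type of two branches depends only on the
level at which they split.

\begin{prp}
  \label{prp:AllStab}
  For every $\eps>0$ there is a neighbourhood $V$ of $1$ such that
  $\ell(G_B)\leq\eps$ for every closed set $B$ in $M$ with
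  $G_B\subseteq V$.
\end{prp}
\begin{proof}
  It is enough to obtain the bound $18\eps$.
  Let $A$ be as in Lemma~\ref{lem:OneStab}, with code $\alpha$.
  For $\beta,\gamma\in G\alpha$ let
  \[
    \rho(\beta,\gamma)
    =\sup\{\ell(g^{-1}h)\colon g\alpha=\beta,\ h\alpha=\gamma\}.
  \]
  This function is symmetric and $G$-invariant, it satisfies the triangle
  inequality, and
  \begin{equation}
    \label{eq:Rho}
    \ell(g^{-1}h)\leq\rho(g\alpha,h\alpha)\leq\ell(g^{-1}h)+2\eps.
  \end{equation}
  By Lemma~\ref{lem:Small} it depends only on $t=\tp(\beta,\gamma)$.
  We write $\rho(t)$ for its value, and similarly $d(t)=d(\beta,\gamma)$.
  For closed $B$, let $t_B$ be the type (over $\emptyset$) of two
  realisations of $\tp(\alpha/B)$ which are independent over $B$.

  We claim that for some $\delta>0$, $d(t_B)<\delta$ implies
  $\rho(t_B)\leq9\eps$.
  Granting this, let $V=\{g\colon d(g\alpha,\alpha)<\delta\}$, and assume
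  that $g\in G_B\subseteq V$.
  Choose $h\in G_B$ with $h\alpha$ independent from $(\alpha,g\alpha)$ over
  $B$.
  Both $(\alpha,h\alpha)$ and $(g\alpha,h\alpha)$ realise $t_B$.
  Hence $d(t_B)<\delta$ and
  $\ell(g)\leq\rho(\alpha,g\alpha)\leq18\eps$, as desired.

  If the claim fails, there are closed sets $B_n$ such that $t_n=t_{B_n}$
  satisfies $d(t_n)\leq4^{-n}$ and $\rho(t_n)>9\eps$.
  Fix $m$.
  By downward induction on $n\leq m$ we construct a closed set $C_n$, an
  extension $p_n$ of $\tp(\alpha)$ over $C_n$, and a family $Q_n$ of
  realisations of $p_n$ indexed by $2^{[n,m)}$.
  Letting $z_n$ denote the type of two $C_n$-independent realisations of
  $p_n$, we shall have, for $n<m$:
  \begin{itemize}
  \item[(a)] Two members of $Q_n$ whose indices first differ at $j$
    realise $z_j$.
  \item[(b)] There are $\beta,\beta',\gamma,\gamma'$ such that
    $(\beta,\beta')\models t_n$, $(\gamma,\gamma')\models z_n$, and both
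    $(\beta,\gamma)$ and $(\beta',\gamma')$ realise $z_{n+1}$.
  \end{itemize}
  Start with $C_m=A$, $p_m=\tp(\alpha/A)$ and $Q_m=(\alpha)$.
  Given stage $n+1$, choose $\beta\models p_{n+1}$ and $C_n$ such that
  \[
    (\beta,C_n)\equiv(\alpha,B_n),\qquad \beta C_n\ind_{C_{n+1}}Q_{n+1}.
  \]
  Since $p_{n+1}$ is stationary, all members of $Q_{n+1}$ have the same
  type over $C_n$, which we call $p_n$.
  Let $(\beta',Q')$ be an independent copy of $(\beta,Q_{n+1})$ over $C_n$.
  The family $Q_n$ consists of $Q_{n+1}$ and $Q'$, told apart by the
  $n$th digit of the index.
  Then (a) holds, and so does (b), with $\gamma$ any member of $Q_{n+1}$
  and $\gamma'$ its copy.
  By (b) we have $d(z_n)\leq4^{-n}+2d(z_{n+1})$.
  As $d(z_m)=0$, it follows that $d(z_n)\leq2\cdot4^{-n}$.

  Now let $m\to\infty$ along a subsequence on which each $z_n$ converges in
  the logic topology, and from now on let $z_n$ denote the limit.
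  By compactness (b) holds for all $n$, and there is a family
  $(\alpha_\eta\colon\eta\in2^\bN)$ satisfying (a).
  The bound on $d(z_n)$ persists, so $\eta\mapsto\alpha_\eta$ is
  continuous.
  The family therefore lies in a separable model, and we may assume that it
  lies in $G\alpha$.

  Let $I=\{n\colon\rho(z_n)>3\eps\}$.
  The $\alpha_\eta$ with $\eta$ supported in $I$ are at mutual
  $\rho$-distance greater than $3\eps$.
  By \eqref{eq:Rho} there cannot be continuum many of them, so $I$ is
  finite.
  For large $n$, (b) then gives
  $\rho(t_n)\leq\rho(z_n)+2\rho(z_{n+1})\leq9\eps$, a contradiction.
\end{proof}

\begin{cor}
  \label{cor:Nearby}
  For every $\eps>0$ there are a closed set $A$ in $M$ and a symmetric
  open neighbourhood $W$ of $1$ such that $\ell(G_{wA})\leq\eps$ for all
  $w\in W$.
  The set $A$ may be taken to contain any given small set in $M$.
\end{cor}
\begin{proof}
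  Take $V$ as above, $W$ with $W^3\subseteq V$, and $A$ so large that
  $G_A\subseteq W$.
  Then $G_{wA}=wG_Aw^{-1}\subseteq V$.
\end{proof}

\section{Small index and automatic continuity}
\label{sec:Main}

\subsection{Intersections}

Let $\cG$ be the group of all sequences $x=(x_n)$ in $G$ which converge to
$1$.
The group $G$ acts on $\cG$ by conjugation.
The quantity
\[
  \|x\|=\limsup_n\ell(x_n)
\]
is subadditive and measures the discontinuity of $\ell$.
For $N\preceq M$, let $\cD_N$ be the normal subgroup of $\cG$ generated by
the commutators $fxf^{-1}x^{-1}$, where $f\in G_N$ and $x\in\cG$.
The point of the next lemma is that it bounds the whole of this group, and
not just its generators.

\begin{lem}
  \label{lem:Comm}
  Let $N\preceq M$ contain a closed set $A$ with $\ell(G_A)\leq\eps$, where
  $\eps\geq0$.
  Then $\|x\|\leq2\eps$ for all $x\in\cD_N$.
\end{lem}
\begin{proof}
  For some $m$, the sequence $x$ is a product of $m$ sequences of the form
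  $(v_nfv_n^{-1})$, with $v\in\cG$ and $f\in G_N$.
  Let $\eta>0$.
  By Corollary~\ref{cor:Nearby} there is a closed $B\supseteq A$ in $M$
  with $\ell(G_{wB})\leq\eta$ for all $w$ close to $1$.
  By Lemma~\ref{lem:Small}(i) there is an isomorphism $M\to N$ over $A$,
  and its restriction to $B$ extends to some $g\in G_A$.
  Thus $G_N$ fixes $gB$ pointwise, and $g^{-1}v_nfv_n^{-1}g$ fixes
  $(g^{-1}v_ng)B$ pointwise.
  As $g^{-1}v_ng\to1$, each of the $m$ factors of $g^{-1}x_ng$ has gauge at
  most $\eta$ for large $n$.
  Therefore $\|x\|\leq2\ell(g)+m\eta\leq2\eps+m\eta$.
  Since $m$ does not depend on $\eta$, we are done.
\end{proof}

\begin{prp}
  \label{prp:Meet}
  Let $\eps\geq0$, let $A$ be a closed set in $M$, and let $W$ be an open
  neighbourhood of $1$ with $\ell(G_{wA})\leq\eps$ for all $w\in W$.
  Let $1\in I\subseteq W$ and $C=\bigcap_{w\in I}wA$.
  Then there is a finite $k\leq|I|$ such that
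  \[
    \limsup_n\ell(g_n)\leq(2k+3)\eps
  \]
  whenever $g_n\to1$ in $G_C$.
\end{prp}
\begin{proof}
  Choose $h\in G_C$ with $hA\ind_CA$.
  By Lemma~\ref{lem:Dense} there are distinct sets $A_1,\ldots,A_k$ among
  the $wA$, $w\in I$, and elements $f_j\in G_{A_{i(j)}}$,
  $1\leq j\leq r$, such that $w_0=(f_1\cdots f_r)^{-1}h\in W$.
  Let $X_j=(f_1\cdots f_j)^{-1}hA$, so that
  \begin{equation}
    \label{eq:Path}
    X_0=hA,\qquad X_r=w_0A,\qquad f_jX_j=X_{j-1}.
  \end{equation}

  We first change the $f_j$, preserving \eqref{eq:Path}, so that they fix
  models.
  In the saturated model choose separable models $N_i$ containing $A_i$,
  with $N_i\ind_{A_i}M$.
  We can glue $f_j$ and the identity of $N_{i(j)}$ over $A_{i(j)}$.
  The resulting maps extend to automorphisms of a single separable model
  $M'$ containing $M$ and all the $N_i$.
  By Lemma~\ref{lem:Small}(i) there is an isomorphism $M'\to M$ which fixes
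  the small set $A_1\cdots A_kX_0\cdots X_r$ pointwise.
  Transporting everything along it, we may assume that $N_i\preceq M$
  contains $A_i$, that $f_j\in G_{N_{i(j)}}$, and that \eqref{eq:Path}
  holds.

  Let $\cD=\cD_{N_1}\cdots\cD_{N_k}$.
  It is a normal subgroup of $\cG$, on which $\|\cdot\|\leq2k\eps$ by
  Lemma~\ref{lem:Comm}.
  Conjugation by $f_j^{\pm1}$ does not change the class of any element of
  $\cG$ modulo $\cD$.
  The same is then true of $f=f_1\cdots f_r$, however large $r$ may be.
  If all the terms of $x\in\cG$ belong to $G_{hA}$, then those of
  $f^{-1}xf$ belong to $G_{w_0A}$, and so
  \begin{equation}
    \label{eq:Far}
    \|x\|\leq2k\eps+\|f^{-1}xf\|\leq(2k+1)\eps.
  \end{equation}

  Now let $g_n\to1$ in $G_C$.
  Choose $s_n\in G_A$ with $s_ng_nA\ind_AhA$.
  By transitivity $s_ng_nA\ind_ChA$, so the restriction of $s_ng_n$ to $A$
  can be glued over $C$ with the identity of $hA$.
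  If $\alpha$ codes $A$, the pair $(s_ng_n\alpha,h\alpha)$ thus lies in the
  orbit of $(\alpha,h\alpha)$.
  It converges to $(\alpha,h\alpha)$, because
  $d(s_ng_n\alpha,\alpha)=d(g_n\alpha,\alpha)$.
  By Lemma~\ref{lem:Small}(iii) there is $x\in\cG$ such that $x_n$ belongs
  to $G_{hA}$ and agrees with $s_ng_n$ on $A$.
  Then $g_n\in G_Ax_nG_A$, and \eqref{eq:Far} gives the required bound.
\end{proof}

\subsection{The main results}

By a \emph{compact quotient} of a Polish group we mean a quotient by a
closed normal subgroup which is compact in the quotient topology.

\begin{thm}
  \label{thm:SIP}
  Let $M$ be a separable, homogeneous, $\aleph_0$-categorical, stable
  metric structure, and let $G=\Aut(M)$.
  Every subgroup of $G$ of index less than $2^{\aleph_0}$ contains $G_C$ for
  some locally invariant set $C$.
  Consequently, the following are equivalent:
  \begin{enumerate}
  \item The group $G$ has the small index property.
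  \item Every compact quotient of an open subgroup of $G$ has the small
    index property.
  \end{enumerate}
\end{thm}
\begin{proof}
  Let $H$ have index less than $2^{\aleph_0}$ and let $\ell$ be the
  associated gauge.
  By Corollary~\ref{cor:Nearby} with $\eps=1/2$, there are $A$ and $W$ with
  $G_{wA}\subseteq H$ for all $w\in W$.
  Let $C=\bigcap_{w\in W}wA$.
  Then $wC\subseteq A$ for $w\in W$, so $C$ is locally invariant by
  Lemma~\ref{lem:LocInv}.
  By Proposition~\ref{prp:Meet} with $\eps=0$ and $I=W$, the subgroup
  $H\cap G_C$ is open in $G_C$.
  By Lemma~\ref{lem:Dense} it is dense, so $G_C\subseteq H$.

  If (ii) holds, the image of $H\cap U_C$ in the compact group $U_C/G_C$ is
  open.
  Since $H\cap U_C$ contains $G_C$, it is open as well, and so is $H$.
  Conversely, the small index property passes to open subgroups, which have
  countable index, and to quotients.
\end{proof}

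\begin{thm}
  \label{thm:AC}
  Let $M$ be a separable, homogeneous, $\aleph_0$-categorical, stable
  metric structure satisfying the chain condition, and let $G=\Aut(M)$.
  The following are equivalent:
  \begin{enumerate}
  \item The group $G$ has automatic continuity.
  \item Every compact quotient of an open subgroup of $G$ has automatic
    continuity.
  \end{enumerate}
\end{thm}
\begin{proof}
  (i) $\Longrightarrow$ (ii).
  A homomorphism $\varphi$ from an open subgroup $U$ into a Polish group
  $H$ induces a homomorphism from $G$ into the Polish group
  $H^{G/U}\rtimes\Sym(G/U)$.
  The latter is continuous, and on $U$ one of its coordinates is $\varphi$.
  Thus $U$ has automatic continuity, and so do its quotients.

  (ii) $\Longrightarrow$ (i).
  Let $\varphi\colon G\to H$ be a homomorphism into a Polish group, let
  $\ell$ be an associated gauge, and let $\eps>0$.
  Take $A$ and $W$ as in Corollary~\ref{cor:Nearby}.
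  By Lemma~\ref{lem:GenPos} there is $w\in W$ such that $C=A\cap wA$ is
  locally invariant.
  By Proposition~\ref{prp:Meet} with $I=\{1,w\}$, we have
  $\|x\|\leq7\eps$ for every $x\in\cG$ with terms in $G_C$.

  Let $\tau$ be the topology on $U_C$ induced by the embedding
  $u\mapsto(u,\varphi(u))$ into $G\times H$.
  It is a second countable group topology in which $G_C$ is closed.
  By (ii), the identity map from the compact group $U_C/G_C$ to
  $(U_C,\tau)/G_C$ is continuous.
  Let $g_n\to1$ in $G$; we may assume that $g_n\in U_C$.
  The classes of the $g_n$ converge to $1$ in $(U_C,\tau)/G_C$, so they
  have representatives $u_n$ converging to $1$ in $\tau$.
  Then $\ell(u_n)\to0$ and $u_n^{-1}g_n\to1$ in $G_C$, whence
  $\limsup\ell(g_n)\leq7\eps$.
  As $\eps$ was arbitrary, $\varphi(g_n)\to1$.
\end{proof}

Condition (ii) of either theorem holds in particular when the compact
quotients in question are finite.
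The case furthest from discrete model theory is especially simple.

\begin{cor}
  \label{cor:Connected}
  Let $M$ be as in Convention~\ref{conv:M}.
  Assume that $\acl(\emptyset)=\dcl(\emptyset)$ and that $G$ has no proper
  open subgroup (for example, that it is connected).
  \begin{enumerate}
  \item The group $G$ has no proper subgroup of index less than
    $2^{\aleph_0}$.
  \item If $M$ satisfies the chain condition, then $G$ has automatic
    continuity.
    Moreover, every separable $\aleph_0$-categorical structure whose
    automorphism group is abstractly isomorphic to $G$ is then
    bi-interpretable with $M$.
  \end{enumerate}
\end{cor}
\begin{proof}
  If $C$ is locally invariant then $U_C=G$, so every element of $C$ has a
  precompact orbit.
  Hence $C=\acl(\emptyset)$ and $G_C=G$.
  The groups $U_C/G_C$, which are the only compact quotients used in the
  proofs above, are therefore trivial.
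  For the last assertion, a continuous isomorphism of Polish groups is a
  homeomorphism, and $\aleph_0$-categorical structures with topologically
  isomorphic automorphism groups are bi-interpretable \cite{BK16}.
\end{proof}

\begin{exm}
  The separable infinite dimensional Hilbert space and the separable
  atomless probability algebra are homogeneous, $\aleph_0$-categorical and
  stable, with connected automorphism groups.
  They have canonical bases in the home sort, and so weakly eliminate
  imaginaries (see \cite[Section~1]{Ben18}).
  A closed set is therefore the definable closure of a finite dimensional
  subspace, or of a finite subalgebra.
  The chain condition and $\acl(\emptyset)=\dcl(\emptyset)$ follow, and
  Corollary~\ref{cor:Connected} gives the automatic continuity theorems of
  \cite{Tsa13} and \cite{BBM13}.
\end{exm}

\begin{exm}
  If $M$ is discrete, then the chain condition holds.
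  Indeed, a closed $C\subseteq\acl(a)$ equals $\acl(a)\cap\acl(a')$, where
  $a'$ is an independent copy of $a$ over $C$.
  There are finitely many possibilities for $\tp(a,a')$, so finitely many
  such $C$ up to conjugacy.
  Being compact in each sort, a closed set is not conjugate to a proper
  subset of itself.
\end{exm}

\begin{exm}
  The obstruction does occur for $\aleph_0$-stable metric structures.
  Let $M$ be the disjoint union of countably many oriented circles, at
  constant distance from one another.
  It is homogeneous, $\aleph_0$-categorical and $\aleph_0$-stable, and
  $G=\mathbf{T}^\bN\rtimes\Sym(\bN)$.
  The stabiliser of one circle is open and maps onto the circle group
  $\mathbf{T}$, which has proper subgroups of countable index.
  Thus $G$ has neither of our two properties.
\end{exm}

\section{Remaining questions}
\label{sec:Qst}

We end with the two hypotheses of our theorems which are invisible in
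discrete logic.

The basic example of a non homogeneous $\aleph_0$-categorical
$\aleph_0$-stable structure is the Banach lattice $L^p[0,1]$,
$1\leq p<\infty$.
Its automorphism group is the group of non singular transformations.
By \cite{Ben18} this group has no non trivial transitive continuous
isometric action on a complete metric space, so no change of sorts brings
it under Convention~\ref{conv:M}.

The same example shows that generic tuples in the sense of \cite{Ben08}
need not exist for $\aleph_0$-categorical $\aleph_0$-stable structures.
The uniform distance on this group is discrete \cite{Ben18}, so an element
$g$ which is generic up to small perturbations would have a comeagre
conjugacy class.
A well-known argument of del Junco excludes this.
By the non singular Rokhlin lemma, for every infinite $I\subseteq\bN$ the
set of $h$ such that $1$ is a cluster point of $(h^n\colon n\in I)$ is a
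dense $G_\delta$, and it is conjugation invariant.
The element $g$ would lie in all these sets, so $g^n\to1$ and $g=1$, which
is absurd.
A general theorem will thus have to avoid generics, as ours does.

\begin{qst}
  Is the equivalence in Theorem~\ref{thm:SIP} true without homogeneity?
\end{qst}

Our proof first breaks down in Lemma~\ref{lem:Attempt}, where types over a
set and its image under an arbitrary automorphism have to be realised
exactly.

The chain condition, on the other hand, is only used to bound the number $k$
in Proposition~\ref{prp:Meet} independently of $\eps$.

\begin{qst}
  Is Theorem~\ref{thm:AC} true without the chain condition?
\end{qst}

\end{document}
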